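\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ldim}{\underline{\dim}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Monotone operators and elliptic measure]{Monotone operators, level sets, and the dimension of elliptic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the Hausdorff dimension of the elliptic measure of a nonnegative solution to $\Div \A(\nabla u)=0$ that vanishes on the boundary of an arbitrary open set in $\R^n$.

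For the Euler--Lagrange equation of any differentiable, convex, $p$-homogeneous integrand, the dimension is at most $n-\frac{1}{10(1+\log 2n)}$. This gap depends neither on $p$ nor on the ellipticity of the equation. For a general monotone field $\A$, we obtain a gap that depends only on the anisotropy of $\A$, and not on its growth or on $n$. In particular, every rotationally invariant monotone equation has a gap of at least $\frac1{10}$.

The proof rests on a nonlocal quantity that is monotone along the level sets of $u$. It uses no second derivatives of $u$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of results}

Let $\Omega\subset U$ be open subsets of $\R^n$, $n\ge 2$. Let $u\ge 0$ solve
\[
\Div \A(\nabla u)=0 \quad\text{in } \Omega ,
\]
vanish on $\p\Omega\cap U$, and be extended by zero to $U$. The elliptic measure of $u$ is the measure $\mu$ on $\p\Omega\cap U$ given by
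\begin{equation}\label{eq-mu}
\int \zeta\,d\mu=-\int \A(\nabla u)\cdot\nabla\zeta ,\qquad \zeta\in C_c^\infty(U).
\end{equation}
Its dimension, $\dim\mu$, is the least Hausdorff dimension of a Borel set of full measure. If $\A(\xi)=\xi$ and $u$ is a Green's function, $\mu$ is harmonic measure. If $\A(\xi)=|\xi|^{p-2}\xi$, it is known as $p$-harmonic measure.

For harmonic measure, Jones and Wolff \cite{JW} proved $\dim\mu\le 1$ in the plane. Bourgain \cite{Bourgain} proved
\[
\dim\mu\le n-b_n
\]
for some $b_n>0$, and Wolff \cite{Wolff} showed that $\dim\mu$ can exceed $n-1$ when $n=3$. Explicit bounds on $b_n$ were given in \cite{BG,ABG}. Very recently the gap was found to be independent of $n$: Badger and Jain \cite{BJ} proved $\dim\mu<n-1+e^{-2}$; see also \cite{Gap}.

For $p$-harmonic measure, a theorem of Lewis \cite{Lewis} yields
\[
\dim\mu\le n-\tau(p,n)
\]
for some $\tau(p,n)>0$; see the discussion in \cite{ALV15}. Examples with dimension greater than $n-1$ were given in \cite{BL,LNV}. Akman, Lewis and Vogel \cite{ALV15,ALV17} treated the class $\A=Df$, where $f$ is $p$-homogeneous, $C^2$ and uniformly convex away from the origin. They proved $\dim\mu\le n-1$ if $p>n$, and also if $p=n$ and the boundary is uniformly fat. Their proof uses that $\log f(\nabla u)$ is a subsolution of the linearized equation, which can fail when $p<n$.

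These results leave open whether the gap is uniform for nonlinear equations, either over the class of equations or in $n$. Arguments of Bourgain's type rely on local estimates whose constants depend on $n$, $p$ and the ellipticity. For equations with measurable coefficients, the gap does close as the ellipticity degenerates \cite{Sweezy}.

In this paper we prove both kinds of uniformity. In Theorem \ref{thm-convex} we show that
\begin{equation}\label{eq-intro-1}
\dim\mu\le n-\frac{1}{10(1+\log 2n)}
\end{equation}
if $\A=Df$, where $f$ is any differentiable convex function that is positively $p$-homogeneous for some $p>1$ and positive away from the origin. This covers the whole class of \cite{ALV17}, for every $p$, with a gap that depends on $n$ alone.

We deduce \eqref{eq-intro-1} from a result on monotone fields. Throughout, $\A:\R^n\to\R^n$ is a Borel map with $\A(0)=0$ and
\begin{equation}\label{eq-mono}
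(\A(\xi)-\A(\xi'))\cdot(\xi-\xi')\ge 0 .
\end{equation}
Given $K\ge1$, we say $\A$ has \emph{distortion at most $K$} if there is $a\in\R^n$ with $|a|\le K-1$ such that, for all $\xi,\xi'$,
\begin{equation}\label{eq-dist}
|\A(\xi)|\,(|\xi'|+a\cdot\xi')+|\A(\xi')|\,(|\xi|+a\cdot\xi)
\le K\big(\A(\xi)\cdot\xi+\A(\xi')\cdot\xi'\big).
\end{equation}
In most examples $a=0$; the vector $a$ is needed for integrands that are not even. In Theorem \ref{thm-main} we show that \eqref{eq-mono} and \eqref{eq-dist} imply
\begin{equation}\label{eq-intro-2}
\dim\mu\le n-\frac{1}{10(1+\log K)} .
\end{equation}
No homogeneity, continuity, growth rate or strict ellipticity is assumed. For instance, Corollary \ref{cor-iso} gives $\dim\mu\le n-\frac1{10}$ for
\[
\Div\Big(\alpha(|\nabla u|)\frac{\nabla u}{|\nabla u|}\Big)=0
\]
with any nondecreasing $\alpha\ge0$. We do not determine the best constants, and for the Laplacian the bound in \cite{BJ} is much stronger than ours.

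The main tool is a monotone quantity. Suppose for the moment that the level sets of $u$ are compact and regular. Let $\mu_t$ be the flux measure of $\A(\nabla u)$ on $\{u=t\}$, and let $P_s$ denote Gaussian convolution with variance $s$. For every nonincreasing function $F$, \eqref{eq-mono} alone implies
\begin{equation}\label{eq-intro-3}
\int_{\R^n}F\big(P_s1_{\{u\le t\}}\big)\,P_s\mu_t\,dx\ \ \text{is nonincreasing in } t .
\end{equation}
On a positive level, the limit of this quantity as $s\to0$ is its value for a half-space. Monotonicity carries that information down to $t=0$, however rough $\p\Omega$ is.

In Section \ref{sec-level} we prove a refinement of \eqref{eq-intro-3}. It shows that, at every small scale, about a third of $\mu$ lies next to a large $\mu$-null set of controlled perimeter. In Section \ref{sec-holes} we show that this property forces a dimension drop for an arbitrary measure. Section \ref{sec-dim} combines the two. The appendix checks that the usual notions of solution are covered.

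\section{Holes and the dimension of a measure}\label{sec-holes}

Let $\gamma_s(x)=(2\pi s)^{-n/2}e^{-|x|^2/2s}$, and let $P_s$ be convolution with $\gamma_s$. Let $\Phi$ be the standard normal distribution function, and let $\varphi=\Phi'$.

In this section, $\nu$ is a nonzero finite measure on $\R^n$ with compact support. A \emph{hole} is a bounded set $E$ of finite perimeter with $|E|>0$ and $\nu(\overline E)=0$. For a hole $E$, put
\[
\Lambda_E(x,s)=1-P_s1_E(x),\qquad I_E(x,s)=P_s|D1_E|(x).
\]
Both functions are positive and smooth. The Gaussian isoperimetric inequality \cite{ST,Borell} (see \cite{CFMP} for sets of finite perimeter) states that
\begin{equation}\label{eq-iso}
\sqrt s\,I_E\ge\varphi\big(\Phi^{-1}(\Lambda_E)\big).
\end{equation}

Fix a real number $k\ge2$, and set
\begin{equation}\label{eq-const}
T=\frac2{15}\Big(\frac34\Big)^{k-2},\qquad
\beta=\frac5{36}\Big(\frac23\Big)^{k-2},\qquad
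c=\frac{9}{10(k+1)} .
\end{equation}
Let $G_s$ be the set of points $x$ for which some hole $E$ satisfies
\begin{equation}\label{eq-good}
\Lambda_E(x,s)<\tfrac12\quad\text{and}\quad \sqrt s\,(\Lambda_E^kI_E)(x,s)<T .
\end{equation}
Let $G_s^*=\{x:\dist(x,G_s)<\beta\sqrt s\}$. Both sets are open.

We first note that a function may be used in place of a set.

\begin{lma}\label{lem-average}
Let $v\in W^{1,1}(\R^n)$ have compact support, with $0\le v\le1$, and suppose $v$ vanishes in a neighborhood of $\nu$-a.e.\ point. If
\[
\lambda:=1-P_sv(x)<\tfrac13\quad\text{and}\quad\sqrt s\,\lambda^kP_s|\nabla v|(x)<T,
\]
then $x\in G_s$.
\end{lma}

\begin{proof}
Let $\iota=P_s|\nabla v|(x)$. Both $\lambda$ and $\iota$ are positive. With $E_\tau=\{v>\tau\}$, Fubini's theorem and the coarea formula give
\[
\lambda=\int_0^1\Lambda_{E_\tau}(x,s)\,d\tau,\qquad \iota=\int_0^1I_{E_\tau}(x,s)\,d\tau .
\]
Hence some $E=E_\tau$ of finite perimeter satisfies $k\Lambda_E/\lambda+I_E/\iota\le k+1$ at $(x,s)$. Then $\Lambda_E\le\frac32\lambda<\frac12$, so $|E|>0$ and $E$ is a hole. The weighted arithmetic--geometric mean inequality gives $\Lambda_E^kI_E\le\lambda^k\iota$.
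\end{proof}

\begin{lma}\label{lem-super}
For a hole $E$ and a vector $h\in\R^n$, let
\[
\Theta_{E,h}(x,s)=\big[(\Lambda_E^kI_E)(x+sh,s)\big]^c\,e^{\frac92 s|h|^2}.
\]
Then $P_{s-r}\Theta_{E,h}(\cdot,r)\le\Theta_{E,h}(\cdot,s)$ for $0<r<s$.
\end{lma}

\begin{proof}
Let $\Psi=(\Lambda_E^kI_E)^{1/(k+1)}$ and $\delta=s-r$. The semigroup property and H\"older's inequality give $P_\delta\Psi(\cdot,r)\le\Psi(\cdot,s)$. Let $Z$ have density $\gamma_\delta$. A translation, followed by H\"older's inequality with exponents $\frac{10}9$ and $10$, gives
\begin{align*}
\E\,\Psi(x+rh+Z,r)^{\frac9{10}}
&=\E\Big[\Psi(x+sh+Z,r)^{\frac9{10}}\,e^{-h\cdot Z-\frac12\delta|h|^2}\Big]\\
&\le\Psi(x+sh,s)^{\frac9{10}}\,e^{\frac92\delta|h|^2}.
\end{align*}
Multiplying by $e^{\frac92r|h|^2}$ proves the lemma.
\end{proof}

Let
\[
\ldim(\nu,y)=\liminf_{r\to0}\frac{\log\nu(B(y,r))}{\log r}
\]
be the lower local dimension. We use two standard facts \cite{Falconer}: $\ldim(\nu,\cdot)\le n$ holds $\nu$-a.e., and the set $\{\ldim(\nu,\cdot)\le d\}$ has Hausdorff dimension at most $d$.

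\begin{thm}\label{thm-holes}
Let $B\subset\R^n$ be open. Suppose that
\begin{equation}\label{eq-third}
\liminf_{s\to0}\int_{G_s^*}\eta\,P_s\nu\,dx\ge\frac13\int\eta\,d\nu
\end{equation}
for every nonnegative $\eta\in C_c^\infty(B)$. Then
\[
\ldim(\nu,y)\le n-\frac{3}{10(k+1)}\qquad\text{for $\nu$-a.e. } y\in B .
\]
\end{thm}

\begin{proof}
Normalize $\nu$ to be a probability measure. Let $Y$ have law $\nu$, let $W_s$ be an independent Brownian motion starting at $0$, and put $X_s=Y+W_s$. The density of $X_s$ is $b(\cdot,s)=P_s\nu$. We let $s$ decrease from $1$ to $0$, and use the filtration $\mathcal F_s=\sigma(X_r:s\le r\le1)$.

For $r<s$, the conditional density of $X_r$ given $\mathcal F_s$ is
\[
y\mapsto b(y,r)\,\gamma_{s-r}(X_s-y)/b(X_s,s).
\]
By Lemma \ref{lem-super}, if $\Theta=\Theta_{E,h}$ or $\Theta=1$, then
\begin{equation}\label{eq-supermart}
\E\Big[\frac{\Theta}{b}(X_r,r)\,\Big|\,\mathcal F_s\Big]\le\frac{\Theta}{b}(X_s,s).
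\end{equation}

\smallskip
\emph{Step 1: runs.} Let $q=1.01$ and $s_i=q^{-2i}$ for $i\ge0$. Call the index $i$ \emph{good} if $X_{s_i}\in G^*_{s_i}$. For a good $i$, there is a pair $(E,h)$ with $s_i|h|^2<\beta^2$ such that \eqref{eq-good} holds at $(X_{s_i}+s_ih,s_i)$. For a fixed pair this is an open condition on $X_{s_i}$. We may therefore choose $(E,h)$ from a fixed countable family, as a Borel function of $X_{s_i}$.

Almost surely, $Y\notin\overline E$ for every $E$ in this family, so $\Lambda_E(X_s+sh,s)\to1$ as $s\to0$. Thus the stopping time
\[
\sigma=\sup\{s<s_i:\Lambda_E(X_s+sh,s)=\Phi(\tfrac34)\}
\]
lies in $(0,s_i)$. We call $[\sigma,s_i]$ a \emph{run}. The first run starts at the first good index. After a run ends at $\sigma$, the next starts at the first good index $j$ with $s_j<\sigma$. In this way $s_i$ lies in a run for every good $i$.

We estimate the growth of $\Theta=\Theta_{E,h}$ over a run. Since $\Phi(\frac34)>0.7733$ and $\varphi(\frac34)>0.3011$, we have $\Phi(\frac34)^2\varphi(\frac34)>0.18$. So \eqref{eq-iso} gives
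\[
\Theta(X_\sigma,\sigma)^{1/c}\ge0.18\,(\tfrac34)^{k-2}\sigma^{-1/2}.
\]
Since $(k+1)(\frac49)^{k-2}\le3$ and $\frac2{15}e^{15(5/36)^2}<0.1781$, \eqref{eq-good} gives
\[
\Theta(X_{s_i},s_i)^{1/c}\le Te^{5(k+1)\beta^2}s_i^{-1/2}\le0.1781\,(\tfrac34)^{k-2}s_i^{-1/2}.
\]
Suppose the run contains $N$ of the numbers $s_j$. Then $\sqrt{s_i/\sigma}\ge q^{N-1}$. As $0.18/0.1781>q$, we obtain
\begin{equation}\label{eq-gain}
\Theta(X_\sigma,\sigma)\ge q^{cN}\,\Theta(X_{s_i},s_i).
\end{equation}

\smallskip
\emph{Step 2: a lower bound on $b$.} Let $M_s$ be the continuous process with $M_1=1$ that is constant between runs and proportional to $\Theta_{E,h}(X_s,s)$ on each run. Only finitely many runs meet any interval $[s,1]$. By \eqref{eq-supermart} and optional sampling at the ends of the runs,
\[
M_s\,b(X_1,1)/b(X_s,s)
\]
is a positive supermartingale as $s$ decreases. It is therefore bounded almost surely.

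Let
\[
\theta=\limsup_{N\to\infty}\frac1N\#\{i<N: i\text{ is good}\},
\]
and suppose $\theta>0$. Then there are infinitely many runs, ending at $\sigma_1>\sigma_2>\cdots$. Let $J_l$ be the number of indices $j$ with $s_j\ge\sigma_l$, and let $R_l$ be the number of these for which $s_j$ lies in a run. The proportion of indices lying in runs does not decrease during a run and does not increase between runs. Hence $\limsup R_l/J_l\ge\theta$. Moreover $M_{\sigma_l}\ge q^{cR_l}$ by \eqref{eq-gain}, and $q^{J_l}>\sigma_l^{-1/2}$. It follows that
\begin{equation}\label{eq-b}
\limsup_{s\to0}\frac{\log b(X_s,s)}{\log s^{-1/2}}\ge c\,\theta .
\end{equation}

\smallskip
\emph{Step 3: the local dimension.} Fix $\kappa\in(0,1)$. Almost surely $|W_s|\le s^{\kappa/2}$ for small $s$, and then
\[
b(X_s,s)\le s^{-n/2}\nu\big(B(Y,2s^{\kappa/2})\big)+s^{-n/2}\exp(-\tfrac12s^{\kappa-1}).
\]
Comparing with \eqref{eq-b} and letting $\kappa\to1$, we get
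\begin{equation}\label{eq-ldim}
\ldim(\nu,Y)\le n-c\,\theta\qquad\text{almost surely}.
\end{equation}
This also holds on $\{\theta=0\}$, since $\ldim(\nu,Y)\le n$.

Let $0\le\eta\in C_c^\infty(B)$. Since $\E|\eta(X_s)-\eta(Y)|\to0$, assumption \eqref{eq-third} gives
\[
\liminf_{i\to\infty}\E\big[\eta(Y)1_{\{i\text{ is good}\}}\big]\ge\tfrac13\E\,\eta(Y).
\]
Averaging over $i$ and using the reverse Fatou lemma, we find $\E[\eta(Y)\theta]\ge\frac13\E\,\eta(Y)$. By \eqref{eq-ldim},
\[
\int\eta\,\big(n-\ldim(\nu,\cdot)\big)\,d\nu\ge\frac c3\int\eta\,d\nu .
\]
As $\eta$ is arbitrary, the theorem follows.
\end{proof}

\begin{rem}
The product $\Lambda_E^kI_E$ combines a gain in volume with a gain in $(n-1)$-dimensional content. In this it resembles Bourgain's alternative \cite{Bourgain}. Stopping when a set reaches a fixed density and then applying isoperimetry is the idea behind the boxing inequality \cite{Gustin}. The process $X_s$ is a time change of the one used in stochastic localization \cite{Eldan}.
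\end{rem}

\section{A monotone quantity on the level sets}\label{sec-level}

We now specify the class of solutions. Write
\[
V=\A(\nabla u),\qquad w=V\cdot\nabla u .
\]
By \eqref{eq-mono}, $w\ge0$. We call $u$ an \emph{admissible solution} if the following hold.
\begin{enumerate}
\item[(a)] $u\in W^{1,1}_{loc}(U)$, $u\ge0$, $u=0$ on $U\setminus\Omega$, and $V,w\in L^1_{loc}(U)$.
\item[(b)] $\Div V=0$ in $\Omega$, and the equation may be tested with $\zeta g(u)$. That is,
\begin{equation}\label{eq-flux}
\int\zeta\,g'(u)\,w=-\int g(u)\,V\cdot\nabla\zeta
\end{equation}
whenever $\zeta\in C_c^\infty(U)$, $g(0)=0$ and $g'\in C_c^\infty(0,\infty)$.
\item[(c)] $\lim_{x\to y}u(x)=0$ for $\mu$-a.e.\ $y$.
\end{enumerate}
Lemma \ref{lem-admissible} shows that this includes weak solutions of $p$-Laplace type equations that vanish continuously, or in the Sobolev sense, on an arbitrary boundary.

To see that $\mu$ is a measure, fix a nondecreasing function $\psi$ on $\R$ with $\psi'\in C_c^\infty(0,1)$, $\psi(0)=0$ and $\psi(1)=1$. Let $\psi_\ep(\tau)=\psi(\tau/\ep)$. Since $V=0$ a.e.\ on $\{u=0\}$, \eqref{eq-flux} gives
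\begin{equation}\label{eq-conv}
\lim_{\ep\to0}\int\zeta\,\psi_\ep'(u)\,w=-\int V\cdot\nabla\zeta=\int\zeta\,d\mu .
\end{equation}
Thus (a) and (b) imply that $\mu$ is a nonnegative Radon measure on $U$ with $\mu(\Omega)=0$.

\begin{thm}\label{thm-level}
Let $\A$ be monotone with distortion at most $K$, and let $u$ be an admissible solution. Let $B$ be an open ball with $\overline B\subset U$ and $\mu(B)>0$. Let $\chi\in C_c^\infty(U)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B$. Then $\nu=\chi\mu$ satisfies \eqref{eq-third} with
\[
k=2+3\log K .
\]
\end{thm}

For the proof, fix $s,\ep>0$. For $t\ge0$, let
\[
v_t=\chi\,\psi_\ep(u-t),\qquad \Lambda=1-P_sv_t,\qquad I=P_s|\nabla v_t| .
\]
For a locally integrable function or vector field $h$, write
\[
\la h\ra=P_s\big(\chi\,\psi_\ep'(u-t)\,h\big),
\]
and put $m=\la w\ra$ and $j=\la V\ra$. The functions $\Lambda$, $m$, $j$ are smooth in $(x,t)$. Taking $g=\psi_\ep'(\cdot-t)$ and $\zeta=\chi\,\gamma_s(x-\cdot)$ in \eqref{eq-flux}, we get the conservation law
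\begin{equation}\label{eq-cont}
\p_tm+\Div j=P_s\big(\psi_\ep'(u-t)\,V\cdot\nabla\chi\big).
\end{equation}
Let $\omega=\sup|\nabla\chi|$. Differentiating $v_t$ gives
\begin{equation}\label{eq-Lambda}
\p_t\Lambda=\la1\ra,\qquad\big|\nabla\Lambda+\la\nabla u\ra\big|\le\omega,\qquad I\le\la|\nabla u|\ra+\omega .
\end{equation}
Since $0\le v_t\le1$, we also have
\begin{equation}\label{eq-grad}
|\nabla\Lambda|\le\frac1{\sqrt{2\pi s}}<\frac2{5\sqrt s}.
\end{equation}

The next lemma says that, up to an error caused by the cutoff, $\Lambda$ increases along the flow of $j/m$. The increase is fast where the perimeter $I$ is large.

\begin{lma}\label{lem-Lambda}
For all $x\in\R^n$ and $t\ge0$,
\begin{align}
m\,\p_t\Lambda+j\cdot\nabla\Lambda&\ge-\omega\,\la|V|\ra,\label{eq-first}\\
m\,\p_t\Lambda+j\cdot\nabla\Lambda&\ge\Big(\frac IK-\frac{2K}{5\sqrt s}-\omega\Big)\la|V|\ra .\label{eq-second}
\end{align}
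\end{lma}

\begin{proof}
For fixed $(x,t)$, the bracket $\la\cdot\ra$ is integration against a finite nonnegative measure. Put $\xi=\nabla u(y)$ and $\xi'=\nabla u(y')$ in \eqref{eq-mono} and \eqref{eq-dist}, and integrate in both $y$ and $y'$. This gives
\begin{align}
m\la1\ra&\ge j\cdot\la\nabla u\ra,\label{eq-int1}\\
Km\la1\ra&\ge\la|V|\ra\big(\la|\nabla u|\ra+a\cdot\la\nabla u\ra\big).\label{eq-int2}
\end{align}
Inequality \eqref{eq-first} follows from \eqref{eq-int1}, \eqref{eq-Lambda} and $|j|\le\la|V|\ra$.

By \eqref{eq-int2}, \eqref{eq-Lambda} and $|a|\le K-1$,
\[
m\,\p_t\Lambda\ge\Big(\frac IK-\frac{K-1}K|\nabla\Lambda|-\omega\Big)\la|V|\ra .
\]
Add $j\cdot\nabla\Lambda\ge-|\nabla\Lambda|\,\la|V|\ra$. Since $2-\frac1K\le K$, \eqref{eq-grad} yields \eqref{eq-second}.
\end{proof}

Away from $G_s$, the gain in \eqref{eq-second} pays for the distance travelled by the flow. To express this, let
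\[
\rho(x)=\min\big\{\beta,\ s^{-1/2}\dist(x,G_s)\big\},\qquad S=27\beta\Lambda^3+\rho ,
\]
with $\rho=\beta$ if $G_s$ is empty. Note that $S(x,t)<\beta$ implies both $\Lambda(x,t)<\frac13$ and $x\in G_s^*$.

\begin{lma}\label{lem-S}
For a.e.\ $x$ and all $t\ge0$ with $S(x,t)<\beta$,
\[
m\,\p_tS+j\cdot\nabla S\ge-2\omega\,\la|V|\ra .
\]
\end{lma}

\begin{proof}
We have
\begin{equation}\label{eq-dS}
m\,\p_tS+j\cdot\nabla S=81\beta\Lambda^2\,(m\,\p_t\Lambda+j\cdot\nabla\Lambda)+j\cdot\nabla\rho ,
\end{equation}
and $81\beta\Lambda^2\le9\beta<2$. On $\{\rho=0\}$ we have $\nabla\rho=0$ a.e., so the claim follows from \eqref{eq-first}.

Suppose $\rho(x)>0$, so that $x\notin G_s$. By (c), $v_t$ vanishes near $\nu$-a.e.\ point. Since $\Lambda<\frac13$, Lemma \ref{lem-average} gives $\sqrt s\,\Lambda^kI\ge T$. Put $L=(\frac32)^{k-2}$. Then $L=K^{3\log(3/2)}\ge K$. By \eqref{eq-const}, $3^{k-2}T=\frac2{15}L^2$ and $\beta=\frac5{36L}$. Therefore
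\[
81\beta\Lambda^2\Big(\frac{\sqrt s\,I}K-\frac{2K}5\Big)
\ge81\beta\Big(\frac{2L}{15}-\frac{2L}{45}\Big)=1 .
\]
By \eqref{eq-second}, the first term on the right of \eqref{eq-dS} is at least $(s^{-1/2}-2\omega)\la|V|\ra$. The second is at least $-s^{-1/2}\la|V|\ra$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-level}]
Fix $0\le\eta\in C_c^\infty(B)$. Fix a smooth nonincreasing function $F:\R\to[0,1]$ with $F=0$ on $[\beta,\infty)$. Define
\[
Q(t)=\int\eta\,F(S)\,m\,dx .
\]

\smallskip
\emph{Step 1: almost monotonicity.} The function $S$ is Lipschitz in $x$. By \eqref{eq-cont} and integration by parts,
\begin{align*}
Q'(t)={}&\int\eta\,F'(S)\,(m\,\p_tS+j\cdot\nabla S)+\int F(S)\,j\cdot\nabla\eta\\
&+\int\eta\,F(S)\,P_s\big(\psi_\ep'(u-t)\,V\cdot\nabla\chi\big).
\end{align*}
Here $F'(S)\le0$, and $F'(S)=0$ unless $S<\beta$. Since $P_s$ preserves integrals, Lemma \ref{lem-S} gives
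\[
Q'(t)\le C\int_{\supp\chi}\psi_\ep'(u-t)\,|V| ,
\]
where $C$ depends only on $\eta$, $\chi$ and $F$. Hence, for $0\le t\le\delta$ and $\ep\le\delta$,
\begin{equation}\label{eq-Q}
Q(0)\ge Q(t)-C\,\mathcal R(\delta),\qquad
\mathcal R(\delta):=\int_{\{0<u<2\delta\}\cap\supp\chi}|V| .
\end{equation}
Note that $\mathcal R(\delta)\to0$ as $\delta\to0$.

\smallskip
\emph{Step 2: the level $t=0$.} Since $F(S)\le1_{G_s^*}$,
\[
Q(0)\le\int\chi\,P_s(\eta1_{G_s^*})\,\psi_\ep'(u)\,w .
\]
The function $\chi P_s(\eta1_{G_s^*})$ is smooth and does not depend on $\ep$. By \eqref{eq-conv}, we can choose $\ep=\ep(s)\le s$ so that
\begin{equation}\label{eq-bottom}
Q(0)\le\int_{G_s^*}\eta\,P_s\nu\,dx+s .
\end{equation}
We keep this choice of $\ep$ from now on.

\smallskip
\emph{Step 3: positive levels.} Fix $\delta>0$. Substituting $x=y+\sqrt s\,z$ and $t=u(y)-\ep\tau$, we have
\begin{equation}\label{eq-avg}
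\int\psi_\delta'(t)Q(t)\,dt
=\iiint\psi_\delta'(t)\,\eta(x)\,F(S(x,t))\,(\chi w)(y)\,\gamma_1(z)\,\psi'(\tau)\,d\tau\,dz\,dy .
\end{equation}
For a.e.\ $y$, the functions $z'\mapsto s^{-1/2}\big(u(y+\sqrt s\,z')-u(y)\big)$ converge in $L^1_{loc}$ to $\nabla u(y)\cdot z'$ as $s\to0$; see \cite[Section 6.1]{EG}. Take such a point $y\in B$ with $u(y)>0$ and $w(y)>0$. Then $\nabla u(y)\ne0$, and we let $N=\nabla u(y)/|\nabla u(y)|$. Fix $z$ and $\tau$.

Since $\ep/\sqrt s\to0$, the functions $z'\mapsto v_t(y+\sqrt s\,z')$ converge locally in measure to $1_{\{N\cdot z'>0\}}$. Hence
\[
\Lambda(x,t)\to\Phi(-N\cdot z)\qquad\text{as } s\to0 .
\]
Moreover $y\in\Omega$, so a small ball $E$ centered at $y$ is a hole. Both $\Lambda_E(x,s)$ and $I_E(x,s)$ tend to $0$. Thus $x\in G_s$ and $\rho(x)=0$ for small $s$.

Under $\gamma_1(z)\,dz$, the variable $\Phi(-N\cdot z)$ is uniformly distributed on $(0,1)$. Fatou's lemma applied to \eqref{eq-avg} therefore gives
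\begin{equation}\label{eq-top}
\liminf_{s\to0}\int\psi_\delta'(t)Q(t)\,dt\ge\int_0^1F(27\beta\lambda^3)\,d\lambda\ \int\eta\,\psi_\delta'(u)\,w .
\end{equation}

Now integrate \eqref{eq-Q} against the probability density $\psi_\delta'(t)$, and use \eqref{eq-bottom} and \eqref{eq-top}. Letting $s\to0$, and then $\delta\to0$ with the help of \eqref{eq-conv}, we obtain
\[
\liminf_{s\to0}\int_{G_s^*}\eta\,P_s\nu\,dx\ge\int_0^1F(27\beta\lambda^3)\,d\lambda\ \int\eta\,d\nu .
\]
As $F$ increases to $1_{(-\infty,\beta)}$, the first factor on the right tends to $\frac13$. This proves \eqref{eq-third}.
\end{proof}

\begin{rem}
If the level sets are compact, no cutoff is needed. The right sides of \eqref{eq-cont} and \eqref{eq-first} then vanish, and these two relations give \eqref{eq-intro-3}. The distortion enters only through \eqref{eq-second}.
\end{rem}

\section{Bounds on the dimension}\label{sec-dim}

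\begin{thm}\label{thm-main}
Let $\Omega\subset U$ be open subsets of $\R^n$. Let $\A$ be a monotone Borel field with $\A(0)=0$ and distortion at most $K$. If $\mu$ is the elliptic measure of an admissible solution, then
\[
\dim\mu\le n-\frac1{10(1+\log K)} .
\]
\end{thm}

\begin{proof}
Let $B$ be an open ball with $\overline B\subset U$ and $\mu(B)>0$. Apply Theorems \ref{thm-level} and \ref{thm-holes} with $k=2+3\log K$. Since $\nu=\mu$ on $B$,
\[
\ldim(\mu,y)\le n-\frac3{10(k+1)}=n-\frac1{10(1+\log K)}
\]
for $\mu$-a.e.\ $y\in B$. Countably many such balls cover $\supp\mu$. The set where this inequality holds thus has full measure, and its Hausdorff dimension obeys the stated bound.
\end{proof}

We first record the case of fields that are isotropic up to a constant factor.

\begin{cor}\label{cor-iso}
Let $\A$ be a monotone Borel field with $\A(0)=0$. Suppose there are $K\ge1$ and a nondecreasing function $\alpha:[0,\infty)\to[0,\infty)$ such that
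\[
\A(\xi)\cdot\xi\ge\alpha(|\xi|)\,|\xi|\quad\text{and}\quad|\A(\xi)|\le K\alpha(|\xi|).
\]
Then the elliptic measure of every admissible solution satisfies \eqref{eq-intro-2}. In particular, if $\A(\xi)=\alpha(|\xi|)\,\xi/|\xi|$, then $\dim\mu\le n-\frac1{10}$.
\end{cor}

\begin{proof}
For $r,r'\ge0$ we have $\alpha(r)r'+\alpha(r')r\le\alpha(r)r+\alpha(r')r'$. This gives \eqref{eq-dist} with $a=0$. If $\A(\xi)=\alpha(|\xi|)\,\xi/|\xi|$, we may take $K=1$, and \eqref{eq-mono} follows from \eqref{eq-dist} by the Cauchy--Schwarz inequality.
\end{proof}

For homogeneous convex integrands, a linear change of variables removes all dependence on the equation.

\begin{thm}\label{thm-convex}
Let $1<p<\infty$. Let $f:\R^n\to[0,\infty)$ be differentiable, convex, positively $p$-homogeneous, and positive away from the origin. Let $\Omega\subset U$ be open subsets of $\R^n$. Suppose $u\ge0$ is a weak solution of
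\[
\Div Df(\nabla u)=0\quad\text{in }\Omega,
\]
with $\zeta u\in W_0^{1,p}(\Omega)$ for all $\zeta\in C_c^\infty(U)$. Then its elliptic measure satisfies
\[
\dim\mu\le n-\frac1{10(1+\log2n)} .
\]
\end{thm}

\begin{proof}
The function $H=(pf)^{1/p}$ is the gauge of a convex body with the origin in its interior. It is therefore the support function of the polar body $\mathcal W$. For $\xi\ne0$, the field $\A=Df$ satisfies
\[
\A(\xi)=H(\xi)^{p-1}DH(\xi),\qquad DH(\xi)\in\mathcal W,\qquad\A(\xi)\cdot\xi=H(\xi)^p .
\]
It is monotone because $f$ is convex.

An invertible linear change of variables $x\mapsto Mx$ replaces $f$ by $f\circ M^{T}$ and $\mathcal W$ by $M\mathcal W$. It replaces $\mu$ by a constant multiple of its image, and so preserves $\dim\mu$. By John's theorem \cite{John}, we may thus assume that
\[
\overline B(a,1)\subset\mathcal W\subset\overline B(a,n)
\]
for some $a\in\R^n$. Since $0\in\mathcal W$, we have $|a|\le n\le2n-1$. The two inclusions give
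\[
|\xi|+a\cdot\xi\le H(\xi)\quad\text{and}\quad|\A(\xi)|\le2n\,H(\xi)^{p-1}.
\]
The left side of \eqref{eq-dist} is therefore at most
\[
2n\big(H(\xi)^{p-1}H(\xi')+H(\xi')^{p-1}H(\xi)\big)\le2n\big(H(\xi)^p+H(\xi')^p\big).
\]
Hence $\A$ has distortion at most $2n$. By Lemma \ref{lem-admissible}, $u$ is admissible, and Theorem \ref{thm-main} applies.
\end{proof}

\begin{rem}
Theorem \ref{thm-convex} gives $\dim\mu<1.96$ in $\R^2$ and $\dim\mu<2.97$ in $\R^3$, for every $p$ and every $f$. By \cite{Wolff,BL,LNV}, these bounds cannot be replaced by $n-1$. We do not know whether the logarithms in \eqref{eq-intro-1} and \eqref{eq-intro-2} are necessary.
\end{rem}

\appendix

\section{Admissibility of weak solutions}

\begin{lma}\label{lem-admissible}
Let $\A$ be a monotone Borel field with $\A(0)=0$. Let $u\ge0$ solve $\Div\A(\nabla u)=0$ in $\Omega$ in the sense of distributions, and extend $u$ by zero to $U$. Then $u$ is admissible in each of the following cases.
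\begin{enumerate}
\item[(i)] $u$ is continuous in $U$, locally Lipschitz in $\Omega$, and satisfies {\rm(a)}.
\item[(ii)] For some $p>1$ and $C\ge1$,
\[
\A(\xi)\cdot\xi\ge C^{-1}|\xi|^p,\qquad|\A(\xi)|\le C|\xi|^{p-1},
\]
and $\zeta u\in W_0^{1,p}(\Omega)$ for all $\zeta\in C_c^\infty(U)$. Here we take the continuous representative of $u$ in $\Omega$.
\end{enumerate}
\end{lma}

\begin{proof}
In case (i), $\zeta g(u)$ is Lipschitz with compact support in $\Omega$, which gives (b). Condition (c) follows from continuity and $\mu(\Omega)=0$.

In case (ii), $u\in W^{1,p}_{loc}(U)$ and $V\in L^{p/(p-1)}_{loc}(U)$, so (a) holds. Since $g$ is Lipschitz and $g(0)=0$, we have $\zeta g(u)\in W_0^{1,p}(\Omega)$, which gives (b).

For (c) we use three standard facts, which can be found in \cite{MZ}. First, $u$ is a nonnegative subsolution in $U$ by \eqref{eq-conv}, so
\[
\sup_{B(y,r)}u\le C'\Big(r^{-n}\int_{B(y,2r)}u^p\Big)^{1/p}
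\]
whenever $\overline B(y,2r)\subset U$. Second, a function in $W_0^{1,p}(\Omega)$, extended by zero, has $L^p$-Lebesgue value $0$ at every point outside $\Omega$, apart from a set of $p$-capacity zero. Third, $\mu=\Div V$ lies locally in the dual of $W^{1,p}$, so it vanishes on sets of $p$-capacity zero. As $\mu(\Omega)=0$, the right side above tends to $0$ as $r\to0$ for $\mu$-a.e.\ $y$.
\end{proof}

\begin{rem}
If $u\in W^{1,p}_{loc}(U)$ is continuous, nonnegative and zero outside $\Omega$, then $\zeta(u-\ep)_+\to\zeta u$ in $W^{1,p}$, so $\zeta u\in W^{1,p}_0(\Omega)$. Thus case (ii) includes the setting of \cite{ALV17}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ALV15} M. Akman, J. Lewis and A. Vogel, \emph{Hausdorff dimension and $\sigma$ finiteness of $p$-harmonic measures in space when $p\ge n$}, Nonlinear Anal. 129 (2015), 198--216; arXiv:1306.5617.

\bibitem{ALV17} M. Akman, J. Lewis and A. Vogel, \emph{$\sigma$-finiteness of elliptic measures for quasilinear elliptic PDE in space}, Adv. Math. 309 (2017), 512--557; arXiv:1509.07068.

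\bibitem{ABG} M. Albert, M. Badger and A. Genschaw, \emph{One-ring Bourgain alternative and a 5-decimal bound on the dimension of harmonic measure}, arXiv:2610.28037.

\bibitem{BG} M. Badger and A. Genschaw, \emph{Lower bounds on Bourgain's constant for harmonic measure}, arXiv:2205.15101.

\bibitem{BJ} M. Badger and R. Jain, \emph{Universal dimension drop for harmonic measure}, arXiv:2612.15393.

\bibitem{BL} B. Bennewitz and J. Lewis, \emph{On the dimension of $p$-harmonic measure}, Ann. Acad. Sci. Fenn. Math. 30 (2005), 459--505.

\bibitem{Borell} C. Borell, \emph{The Brunn--Minkowski inequality in Gauss space}, Invent. Math. 30 (1975), 207--216.

\bibitem{Bourgain} J. Bourgain, \emph{On the Hausdorff dimension of harmonic measure in higher dimension}, Invent. Math. 87 (1987), 477--483.

\bibitem{CFMP} A. Cianchi, N. Fusco, F. Maggi and A. Pratelli, \emph{On the isoperimetric deficit in Gauss space}, Amer. J. Math. 133 (2011), 131--186.

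\bibitem{Gap} \emph{A dimension-independent gap for harmonic measure}, preprint, arXiv:2612.11001.

\bibitem{Eldan} R. Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. 23 (2013), 532--569.

\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem{Falconer} K. Falconer, \emph{Techniques in Fractal Geometry}, Wiley, 1997.

\bibitem{Gustin} W. Gustin, \emph{Boxing inequalities}, J. Math. Mech. 9 (1960), 229--239.

\bibitem{John} F. John, \emph{Extremum problems with inequalities as subsidiary conditions}, in: Studies and Essays Presented to R. Courant, Interscience, 1948, 187--204.

\bibitem{JW} P. Jones and T. Wolff, \emph{Hausdorff dimension of harmonic measures in the plane}, Acta Math. 161 (1988), 131--144.

\bibitem{Lewis} J. Lewis, \emph{On a conditional theorem of Littlewood for quasiregular entire functions}, J. Anal. Math. 62 (1994), 169--198.

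\bibitem{LNV} J. Lewis, K. Nystr\"om and A. Vogel, \emph{On the dimension of $p$-harmonic measure in space}, J. Eur. Math. Soc. 15 (2013), 2197--2256.

\bibitem{MZ} J. Mal\'y and W. P. Ziemer, \emph{Fine Regularity of Solutions of Elliptic Partial Differential Equations}, Amer. Math. Soc., 1997.

\bibitem{ST} V. N. Sudakov and B. S. Tsirel'son, \emph{Extremal properties of half-spaces for spherically invariant measures}, J. Soviet Math. 9 (1978), 9--18.

\bibitem{Sweezy} C. Sweezy, \emph{The Hausdorff dimension of elliptic measure---a counterexample to the Oksendahl conjecture in $\R^2$}, Proc. Amer. Math. Soc. 116 (1992), 361--368.

\bibitem{Wolff} T. Wolff, \emph{Counterexamples with harmonic gradients in $\R^3$}, in: Essays on Fourier Analysis in Honor of Elias M. Stein, Princeton Univ. Press, 1995, 321--384.

\end{thebibliography}

\end{document}
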